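\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\IC}{\mathbf{C}}
\newcommand{\IR}{\mathbf{R}}
\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\IN}{\mathbf{N}}
\newcommand{\IG}{\mathbf{G}}
\newcommand{\IQbar}{\overline{\mathbf{Q}}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sL}{{}^*\!L}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Unlikely Intersections above Special Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

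\begin{abstract}
Let $S$ be a special subvariety of the moduli space of principally
polarized abelian varieties and let $A$ be a complex abelian variety. For
subvarieties of $S\times A$ of any dimension, we prove the Zilber--Pink
Conjecture for intersections with the special subvarieties that lie above
a point of $S$. The full conjecture follows if $S$ is a curve. We combine
the recent solution of the abelian case with the reciprocity law for
special points and a count of $p$-adic periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ag$ be the coarse moduli space of principally polarized abelian
varieties of dimension $g$, let $S\subset\Ag$ be a special subvariety, and
let $A$ be a complex abelian variety. The conjectures of Zilber
\cite{Zilber} and Pink \cite{Pink}, formulated for $S\times A$, predict
that a subvariety of this product rarely meets a special subvariety in more
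than the expected dimension. Here we confirm the prediction for all special
subvarieties that lie above a point of $S$.

A \emph{special subvariety} of $S\times A$ is the product of a special
subvariety of $S$ with a component of an algebraic subgroup of $A$. Say
$X\subset S\times A$ is a subvariety and $Z$ is special. An irreducible
component $Y$ of $X\cap Z$ is \emph{atypical} if
\begin{equation*}
\dim Y>\dim X+\dim Z-\dim(S\times A).
\end{equation*}

\begin{theorem}
\label{thm:main}
Let $X\subset S\times A$ be an irreducible subvariety over $\IC$ that lies
in no proper special subvariety of $S\times A$. Let $Z$ run over the
special subvarieties that project to a point of $S$. Then the union of the
atypical components of all $X\cap Z$ is not Zariski dense in $X$.
\end{theorem}

For $A=0$ this is the Andr\'e--Oort Conjecture for $\Ag$, a theorem of
Tsimerman \cite{Tsimerman}. If $S$ is a point it is the Zilber--Pink
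Conjecture for abelian varieties. The latter is proved over $\IQbar$ in a
recent preprint of OpenAI \cite{OpenAI}, and Barroero and Dill \cite{BD}
had reduced the complex case to this one. Both results are inputs to our
proof. They do not directly imply the theorem, as the fiber of $X$ in which
the intersection takes place moves with the special point.

Some mixed cases were known. Pila \cite{Pila} treated torsion points above
special points for products of modular and elliptic curves. If $A$ has
complex multiplication, the case of torsion points belongs to the mixed
Andr\'e--Oort Conjecture, cf.\ Gao \cite{GaoAO}. Buium and Poonen
\cite{BP} studied Heegner points in groups of finite rank. The work closest
to ours is that of Pila and Tsimerman \cite{PTCM}. They allow subgroups of
any dimension, and their $X$ is a power of a correspondence between a
modular or Shimura curve and an elliptic curve. Such an $X$ is finite over
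$S$. So the height of a point of $X$ is controlled by the height of the
special point below it.

This control is lost if the fibers of $X\rightarrow S$ have positive
dimension. For example, let $\varphi:Y_0(N)\rightarrow A_0$ be a modular
parametrization of an elliptic curve and let $C\subset A_0^2$ be an
irreducible curve that lies in no proper algebraic subgroup. Consider the
triples $(x_1,x_2,c)$ in $Y_0(N)^2\times C$ such that $x_1,x_2$ are CM
points and
\begin{equation*}
c=(m\varphi(x_1),n\varphi(x_2))\quad\text{for some}\quad m,n\in\IZ.
\end{equation*}
There is no evident bound for $m$ and $n$ in terms of $x_1$ and $x_2$.
Theorem \ref{thm:main}, applied to a threefold in $\mathcal A_2\times
A_0^4$, shows that these triples are not Zariski dense.

Over a curve we obtain the whole conjecture. We state it in the form used
by Habegger and Pila \cite{HP}. The \emph{defect} of an irreducible
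subvariety is its codimension in the smallest special subvariety containing
it. An irreducible $Y\subset X$ is \emph{optimal} if every strictly larger
irreducible subvariety of $X$ has strictly larger defect.

\begin{theorem}
\label{thm:curve}
Suppose $\dim S=1$. Then every irreducible subvariety of $S\times A$
contains only finitely many optimal subvarieties. In particular, the
Zilber--Pink Conjecture holds for $Y(1)\times A$.
\end{theorem}

As in the strategy of Pila and Zannier \cite{PZ}, we compare a large Galois
orbit with a counting theorem. But we never bound the degree of the
subgroup $H\subset A$ that is involved. On points over a fixed $p$-adic
field, membership in $H$ is, up to torsion, a linear condition on the
logarithm. This is the principle behind Chabauty's method \cite{Chabauty},
and it places all $H$ in one subanalytic family. We count the $p$-adic
periods of special points in this family using a theorem of Cluckers,
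Comte, and Loeser \cite{CCL}. Their theorem was applied to $p$-adic
uniformization by Chambert-Loir and Loeser \cite{CLL}. We pass from
$p$-adic to complex periods as Lawrence and Venkatesh \cite{LV} do.

For this to work, all conjugates of our point must lie in a fixed $p$-adic
field. We show that they do in a minimal counterexample. Otherwise many
conjugates of the special point would also be its Hecke translates, a
phenomenon familiar from Edixhoven's work \cite{Edixhoven}. Taken together,
the corresponding conjugates in $A$ would violate the Zilber--Pink
Conjecture for a power of $A$. The use of powers is related to uniformity
arguments of Scanlon \cite{Scanlon} and Stoll \cite{Stoll}. We organize it
with a predimension of the kind used by Hrushovski and by Zilber
\cite{Zilber}. The proof is not effective.

Section \ref{sec:notation} introduces the predimension and section
\ref{sec:geometric} relates it to atypical intersections. In section
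\ref{sec:cm} we draw two consequences from the reciprocity law. The
counting is done in section \ref{sec:periods}. In section \ref{sec:galois}
we study the conjugates of a minimal counterexample, and section
\ref{sec:proof} completes the proofs.

\section{Notation}
\label{sec:notation}

Subvarieties are closed and abelian varieties may have dimension $0$. We
refer to Moonen \cite{Moonen} for special and weakly special subvarieties
of $\Ag$. Special subvarieties are defined over $\IQbar$ and contain a
Zariski dense set of special points. Components of their intersections are
special. A weakly special subvariety that contains a special point is
special. The Andr\'e--Oort Theorem \cite{Tsimerman} states that an
irreducible subvariety of $\Ag^n$ with a Zariski dense set of special
points is special. Our second main input is the following result.

\begin{theorem}[OpenAI, Barroero--Dill]
\label{thm:abelian}
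Let $X$ be an irreducible subvariety of a complex abelian variety $A$ that
lies in no proper algebraic subgroup. Let $H$ run over the algebraic
subgroups of $A$. The union of the components $Y$ of all $X\cap H$ with
$\dim Y>\dim X+\dim H-\dim A$ is not Zariski dense in $X$.
\end{theorem}
\begin{proof}
Combine Theorem 1.1 \cite{OpenAI} and Theorem 1.5 \cite{BD}.
\end{proof}

We fix an algebraically closed field $L\subset\IC$ of finite transcendence
degree over $\IQ$ and a non-principal ultrafilter on $\IN$. The words
\emph{almost all} refer to this ultrafilter. Let $\sL$ be the ultrapower of
$L$. An $\sL$-point $x$ of a variety over $L$ is the class of a sequence of
$L$-points $x_i$. The \emph{locus} of $x$ is the smallest subvariety over
$L$ that contains it. It is irreducible and its dimension is the
transcendence degree $\td(x)$ of $L(x)$ over $L$. We write
$\td(x/y)=\td(x,y)-\td(y)$.

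We use two standard facts. First, if $X$ is irreducible, then any Zariski
dense subset of $X(L)$ contains a sequence whose class has locus $X$. This
holds since $L$ is countable. Second, an ultraproduct of finite sets is
uncountable unless their cardinalities are bounded for almost all $i$.

We call $s\in\Ag^n(\sL)$ \emph{special} if almost all $s_i$ are special.
Special points are then Zariski dense in the locus of $s$, so this locus is
special.

Let $A$ be any abelian variety over $L$ and $P\in A(\sL)$. We let
$\lambda(P)$ be the dimension of the smallest algebraic subgroup over $L$
that contains $P$. We let $\rho(P)$ be the dimension, for almost all $i$,
of the smallest algebraic subgroup that contains $P_i$. For a special
$s\in\Ag(\sL)$ we set
\begin{equation*}
\delta(P/s)=\td(P/s)+\rho(P)-\lambda(P).
\end{equation*}
None of these numbers changes if $P$ is replaced by a non-zero multiple. So
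after shrinking $A$ we can always arrange that $\lambda(P)=\dim A$. We will
prove the following statement by induction on $n\ge 0$:
\begin{equation}
\tag{$*_n$}
\delta(P/s)\ge 0\quad\text{for all $A$, all $P$, and all special $s$ with
$\td(s)\le n$.}
\end{equation}

\begin{lemma}
\label{lem:lower}
We always have $\delta(P/s)\ge-\td(s)$. In particular, $(*_0)$ holds.
\end{lemma}
\begin{proof}
We may assume $\lambda(P)=\dim A$. Let $X$ be the locus of $P$. If $\dim
X+\rho(P)<\dim A$, then almost all $P_i$ lie in the union described in
Theorem \ref{thm:abelian}. The Zariski closure of this union is a proper
subvariety of $X$ over $L$, which is a contradiction. Thus
$\td(P)+\rho(P)\ge\lambda(P)$. Finally, $\td(P/s)\ge\td(P)-\td(s)$.
\end{proof}

\section{A Geometric Reduction}
\label{sec:geometric}

A \emph{weakly special} subvariety of $\Ag\times A$ is the product of a
weakly special subvariety of $\Ag$ with a translate of an abelian
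subvariety of $A$. The \emph{weak defect} of an irreducible subvariety is
its codimension in the smallest weakly special subvariety containing it.

By a \emph{splitting} we mean a finite morphism $f:S_1\times
S_2\rightarrow\Ag$ that comes from a product decomposition of the adjoint
of a Shimura subdatum. The connected Shimura varieties $S_1$ and $S_2$ may
be points. All these data are defined over $\IQbar$, and $f(y,z)$ is
special if and only if $y$ and $z$ are.

\begin{theorem}[Gao]
\label{thm:gao}
Let $X\subset\Ag\times A$ be an irreducible subvariety. There is a finite
set of pairs $(f,B)$, with $f$ a splitting and $B\subset A$ an abelian
subvariety, such that the following holds. Each irreducible $Y\subset X$
lies in an irreducible $W\subset X$ whose weak defect is at most that of
$Y$, and such that the smallest weakly special subvariety containing $W$ is
\begin{equation*}
f(S_1\times\{z\})\times(a+B)
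\end{equation*}
for one of these pairs and some $z\in S_2$ and $a\in A$.
\end{theorem}
\begin{proof}
Choose $W$ maximal subject to the first two conditions. Then $W$ is weakly
optimal in the sense of Gao. We regard $A$ as a fiber of a universal
abelian variety and apply Theorem 8.2 \cite{GaoAS}, after adding a level
structure, to the product of $\Ag$ with this universal family.
\end{proof}

For the rest of this section $S\subset\Ag$ is special, and $A$ and the
irreducible subvariety $X\subset S\times A$ are defined over $L$. We assume
that $X$ dominates $S$ and that its projection to $A$ lies in no proper
algebraic subgroup.

Let $0\le e\le\dim S$. We call an irreducible $Y\subset X$ over $L$
\emph{$e$-exceptional} if the Zariski closure $T$ of its projection to $S$
is special with $\dim T\ge e$, and if $Y\subset T\times H$ for an algebraic
subgroup $H\subset A$ with
\begin{equation}
\label{eq:exceptional}
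\dim Y>\dim X+\dim T+\dim H-\dim S-\dim A.
\end{equation}

\begin{proposition}
\label{prop:geometric}
If $(*_{\dim S-e})$ holds, then the union of the $e$-exceptional
subvarieties is not Zariski dense in $X$.
\end{proposition}
\begin{proof}
Suppose that the union is dense. In an $e$-exceptional subvariety the
$L$-points above special points are Zariski dense. So there are
$e$-exceptional $Y_i\subset T_i\times H_i$ and points $(s_i,P_i)\in
Y_i(L)$, with $s_i$ special, such that $(s,P)$ has locus $X$. Then
$\td(s)=\dim S$ and $\lambda(P)=\dim A$.

Let $W_i\supset Y_i$ and $z_i$ be given by Theorem \ref{thm:gao}. For
almost all $i$ the pair $(f,B)$ and all dimensions below are independent of
$i$, and we consider only such $i$. The variety $Y_i$ lies in the product
of $T_i$ with a translate of the identity component of $H_i\cap B$.
Comparing weak defects gives
\begin{equation}
\label{eq:defects}
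\dim S_1+\dim B-\dim W_i\le\dim T_i+\dim(H_i\cap B)-\dim Y_i.
\end{equation}
Moreover, $T_i\subset f(S_1\times\{z_i\})\subset S$, and so $\dim S_1\ge e$.

We choose an irreducible $\widetilde W_i\subset
S_1\times\{z_i\}\times(P_i+B)$ that maps onto $W_i$, and a point
$(y_i,z_i,P_i)$ on it above $(s_i,P_i)$. The points $y_i$ and $z_i$ are
special. Almost all $\widetilde W_i$ lie in the same component $\widetilde
X$ of the preimage of $X$ in $S_1\times S_2\times A$. As $\td(y,z,P)=\dim
X\ge\dim\widetilde X$, the locus of $(y,z,P)$ is $\widetilde X$.

Let $P'$ be the image of $P$ in $A/B$. The generic fiber of $\widetilde
X\rightarrow S_2\times A/B$ has dimension $\dim X-\td(z,P')$. For almost
all $i$ this is also the local fiber dimension at $(y_i,z_i,P_i)$. Since
$\widetilde W_i$ lies in a fiber,
\begin{equation}
\label{eq:fiber}
\dim W_i\le\dim X-\td(z,P').
\end{equation}

The product of $S_1$ with the locus of $z$ is mapped into $S$ by the finite
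morphism $f$. Hence
\begin{equation*}
\dim S_1+\td(z)\le\dim S=\td(y,z)\le\dim S_1+\td(z).
\end{equation*}
Fix a special point $y_0\in S_1$ and put $s'=f(y_0,z)$. It is special, and
$z$ is algebraic over $L(s')$. So $\td(s')=\dim S-\dim S_1\le\dim S-e$.
From (\ref{eq:defects}) and (\ref{eq:fiber}) we get
\begin{equation*}
\td(P'/s')\le\dim X-\dim S-\dim B+\dim T_i+\dim(H_i\cap B)-\dim Y_i.
\end{equation*}
We also have $\lambda(P')=\dim A-\dim B$ and $\rho(P')\le\dim
H_i-\dim(H_i\cap B)$. Therefore
\begin{equation*}
\delta(P'/s')\le\dim X+\dim T_i+\dim H_i-\dim S-\dim A-\dim Y_i.
\end{equation*}
This is negative by (\ref{eq:exceptional}), contrary to $(*_{\dim S-e})$.
\end{proof}

\section{Complex Multiplication}
\label{sec:cm}

Let $G=\mathrm{GSp}_{2g}$ and let $\mathcal H$ be the Siegel double space,
so that
\begin{equation*}
\Ag(\IC)=G(\IQ)\backslash\mathcal H\times G(\Af)/G(\widehat\IZ).
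\end{equation*}
A special point can be written as $s=[h,1]$ where the Mumford--Tate group
$M$ of $h$ is a torus. The Hodge cocharacter of $h$ is $z\mapsto
z\varepsilon+1-\varepsilon$ for an idempotent matrix $\varepsilon$ of rank
$g$. We call a number field $E\subset\IC$ \emph{admissible} for $s$ if it
contains the entries of $\varepsilon$. The splitting field of $M$ is
admissible and its degree is bounded in terms of $g$.

Say $E$ is admissible. The conjugates of $\varepsilon$ commute, and
\begin{equation}
\label{eq:reflex}
r(a)=\prod_{\tau:E\rightarrow\IC}
\bigl(\tau(a)\tau(\varepsilon)+1-\tau(\varepsilon)\bigr)
\end{equation}
defines a homomorphism $\mathrm{Res}_{E/\IQ}\IG_m\rightarrow M$. The
reciprocity law, cf.\ sections 12 and 14 of \cite{Milne}, states that
$E(s)/E$ is abelian and that
\begin{equation*}
\sigma_a(s)=[h,r(a)]
\end{equation*}
for all finite ideles $a$ of $E$. Here $a\mapsto\sigma_a$ is the Artin map
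with the appropriate sign convention. The group $M(\IR)$ is compact modulo
scalars. So $r$ maps the split torus
$\IG_m\subset\mathrm{Res}_{E/\IQ}\IG_m$ into the scalars. Scalar ideles
act trivially on $\Ag(\IC)$, and hence
\begin{equation}
\label{eq:anticyc}
\sigma_a(s)=s\quad\text{for all finite ideles $a$ of $\IQ$.}
\end{equation}

The first lemma is a uniform variant of the finiteness of torsion over ring
class fields, cf.\ Nekov\'a\v r and Schappacher \cite{NS}.

\begin{lemma}
\label{lem:torsion}
Let $A$ be an abelian variety over a finitely generated field $K\subset\IC$
and let $d\ge 1$. There is an integer $N\ge1$ such that the following
holds. Let $s\in\Ag$ be special and let $E$ be admissible with $[E:\IQ]\le
d$. Then $NQ=0$ for every torsion point $Q$ of $A$ of degree at most $d$
over $KE(s)$.
\end{lemma}
\begin{proof}
We spread $A$ out to an abelian scheme over a normal variety with function
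field $K$ and specialize at a fixed closed point. This preserves the order
of $Q$ and does not increase its degree. So after enlarging $E$ and $d$ we
may assume that $K$ is a number field contained in $E$.

Let $p$ be a prime above which $A$ has good reduction. We will find
$N_p\ge1$ that kills all $Q$ as in the statement whose order is a power of
a prime $\ell\ne p$. The lemma follows by using two values of $p$ and
splitting $Q$ into its primary parts.

Let $W$ be the group generated by the conjugates of $Q$ over $E$. It is an
$\ell$-group of rank at most $2\dim A$, so $2\dim A$ of these conjugates
generate it. Each of them has degree at most $d$ over $E(s)$ because
$E(s)/E$ is Galois. Let $\Gamma=\Gal(E(s,W)/E)$. Its subgroup $\Gamma_0$
fixing $E(s)$ has order at most $n=d^{2\dim A}$ and contains all
commutators. So conjugacy classes in $\Gamma$ have at most $n$ elements.
Thus centralizers have index at most $n$, and all $n!$-th powers are
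central.

For each prime $\fp\mid p$ of $E$ we choose an element $\varphi_\fp$ of a
Weil group at $\fp$ that lifts the local Artin symbol of $p^{\pm1}$. We
take the same sign for all $\fp$, such that $\varphi_\fp$ induces a
positive power of Frobenius. By (\ref{eq:anticyc}) the product of the
$\varphi_\fp$ fixes $E(s)$. So the product of the central elements
$\varphi_\fp^{n!}$ of $\Gamma$ lies in $\Gamma_0$. It follows that the
elements $u_\fp=\varphi_\fp^{(n!)^2}$ commute in $\Gamma$ and have product
$1$.

By Weil's theorem, the action of $u_\fp$ on $W$ is annihilated by a monic
$\chi_\fp\in\IZ[U_\fp]$ all of whose complex roots have modulus greater
than $1$. These polynomials come from a finite set that depends only on
$A,p,$ and $d$. So $W$ is a module over the finite free $\IZ$-algebra
\begin{equation*}
\IZ[U_\fp;\ \fp\mid p]/(\chi_\fp;\ \fp\mid p)
\end{equation*}
and is killed by $\prod_\fp U_\fp-1$. This element divides its norm. The
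norm is the product of the numbers $\prod_\fp\alpha_\fp-1$, where
$\alpha_\fp$ runs over the roots of $\chi_\fp$. It is therefore a non-zero
integer from a finite set, and we obtain $N_p$.
\end{proof}

Let $p$ be an odd prime and $m\ge0$. We write $\cT_m([h,1])$ for the set of
all $[h,\gamma]$ with $\gamma\in G(\IQ_p)$ such that $p^m\gamma$ and
$p^m\gamma^{-1}$ are integral matrices. Then $\cT_m$ is a finite union of
Hecke correspondences. In particular, it is a finite algebraic
correspondence on $\Ag$ defined over $\IQbar$.

\begin{lemma}
\label{lem:hecke}
For all $d,n\ge1$ there is $m\ge 0$ such that the following holds. Let
$s\in\Ag$ be special and let $E$ be admissible with $[E:\IQ]\le d$. If
$\cT_m(s)$ contains at most $n$ conjugates of $s$ over $E$, then the
decomposition groups of $E(s)/E$ above $p$ have order at most $n$.
\end{lemma}
\begin{proof}
Let $w$ be a common multiple of the orders of all torsion elements of
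$\mathrm{GL}_{2g}(\IQ)$, and let $j=1+\mathrm{ord}_p(w\cdot n!)$. By
Cramer's rule there is $m$ such that $p^m\gamma^{\pm1}$ are integral
whenever $d!\,p^{jd}\gamma$ is integral and
$0\le\mathrm{ord}_p\det\gamma\le gdn$.

Fix $\fp\mid p$ and let $\cO$ be the ring of integers of $E_\fp$. We regard
elements of $E_\fp^\times$ as ideles. We first claim that
\begin{equation}
\label{eq:stabilizer}
r(a)^w\text{ is integral if $a\in\cO^\times$ and $\sigma_a(s)=s$.}
\end{equation}
Indeed, in this case $r(a)=q\kappa$, where $\kappa\in G(\widehat\IZ)$ and
where $q\in G(\IQ)$ centralizes $h$. So $q$ centralizes $M$, and the three
elements commute. Both $r(a)$ and $\kappa$ lie in compact subgroups of
$G(\Af)$, hence so does $q$. In particular, $\det q=\pm1$. The centralizer
of $h$ in $G(\IR)$ is compact modulo scalars, so $q$ also lies in a compact
subgroup of $G(\IR)$. Thus $q$ has finite order and $r(a)^w=\kappa^w$, as
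claimed.

By (\ref{eq:reflex}), the restriction of $r$ to $E_\fp^\times$ extends to a
polynomial map of degree at most $d$ from the $\IQ_p$-vector space $E_\fp$
to matrices over $\IQ_p$. It satisfies $\det r(a)=N_{E_\fp/\IQ_p}(a)^g$.
Let $c\ge0$ be the least integer such that $r$ takes integral values on
$1+p^c\cO$. For $x\in\cO$ the polynomial $u\mapsto r(1+up^cx)$ is integral
on $\IZ$. So its coefficients become integral after multiplication by $d!$.
Substituting $u=p^{-j}$ shows that $d!\,p^{jd}r(a)$ is integral on
$1+p^{c-j}\cO$. Our choice of $m$ gives
\begin{equation}
\label{eq:near}
\sigma_a(s)\in\cT_m(s)\quad\text{if $a\in1+p^{c-j}\cO$ and
$0\le\mathrm{ord}_\fp(a)\le n$.}
\end{equation}

Suppose $c>j$. Then $1+p^{c-j}\cO$ is a group of units, and the orbit of
$s$ under it has at most $n$ elements by (\ref{eq:near}). So its $n!$-th
powers fix $s$. By (\ref{eq:stabilizer}), the map $r$ is integral on its
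$(w\cdot n!)$-th powers. As $p$ is odd, these powers make up
$1+p^{c-1}\cO$. This contradicts the minimality of $c$.

Hence $c\le j$, and (\ref{eq:near}) applies to all $a\in\cO$ with
$\mathrm{ord}_\fp(a)\le n$. These $a$ have at most $n$ images in
$\Gal(E(s)/E)$. In particular, the image of a uniformizer has order at most
$n$. So the same $a$ already exhaust the image of $E_\fp^\times$, which is
the decomposition group.
\end{proof}

\section{Counting $p$-adic Periods}
\label{sec:periods}

From now on we fix a prime $p\ge5$ and a field isomorphism
$\IC\cong\IQbar_p$. Every finitely generated subfield of $\IC$ then lies in
a finite extension of $\IQ_p$. We recall that $\IQ_p$ has only finitely
many extensions of any given degree.

Subanalytic sets are meant in the sense of Denef and van den Dries, as in
\cite{CCL}. They are stable under Boolean operations and projections. An
\emph{algebraic arc} through $z\in\IQ_p^N$ is a non-constant map
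$\IZ_p\rightarrow\IQ_p^N$, given by convergent power series, that sends $0$
to $z$ and whose image lies on an algebraic curve. Heights are absolute
multiplicative Weil heights.

\begin{theorem}[Cluckers--Comte--Loeser]
\label{thm:ccl}
Let $Z\subset\IQ_p^l\times\IQ_p^N$ be subanalytic, let $d\ge1$, and let
$\epsilon>0$. There is $c>0$ such that the following holds for all
$y\in\IQ_p^l$ and $B\ge1$. Among the points of the fiber $Z_y$ whose
coordinates are algebraic of degree at most $d$ and height at most $B$, all
but at most $cB^\epsilon$ have an algebraic arc through them with image in
$Z_y$.
\end{theorem}
\begin{proof}
By the counting theorem for families in section 4.2 of \cite{CCL}, these
points are covered by at most $cB^\epsilon$ blocks contained in $Z_y$. A
block is either a point, or a smooth subanalytic set of pure positive
dimension that lies in a smooth semi-algebraic set of the same dimension.
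In the second case the two sets agree near each point of the block. Cutting
with a suitable affine subspace gives an arc.
\end{proof}

Let $\cM$ be the moduli scheme over $\IZ[1/3]$ of principally polarized
abelian varieties of dimension $g$ with full level $3$ structure. We write
$J_x$ for the abelian variety attached to a point $x$, and $\pi$ for the
finite map from the generic fiber of $\cM$ to $\Ag$. If $x$ is special,
then $\Delta(x)$ is the absolute value of the discriminant of the center of
$\End(J_x)$. It depends only on the Galois orbit of $\pi(x)$. Tsimerman, in
section 5 of \cite{Tsimerman}, proved that there is $b>0$ with
\begin{equation}
\label{eq:tsimerman}
[\IQ(\pi(x)):\IQ]\gg\Delta(x)^b,
\end{equation}
where $b$ and the implicit constant depend only on $g$.

Let $k$ be a finite extension of $\IQ_p$. Abelian varieties with complex
multiplication have potentially good reduction. So all special points of
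$\cM(k)$ lie in the compact manifold $\cM(\cO_k)$.

Each point of $\cM(\cO_k)$ lies in a ball $U$ on which the polarized
reduction $J_0$ of $J_x$ is constant and on which the Gauss--Manin
connection has a basis of horizontal sections. These sections identify the
spaces $H^1_{\rm dR}(J_x)$, for $x\in U$, with one space $V$. By Berthelot
and Ogus, section 2 of \cite{BO}, this is the identification given by the
crystalline cohomology of $J_0$. In particular, $\End(J_0)$ acts on $V$,
and an endomorphism of $J_x$ acts on $V$ through its reduction. Because of
the level structure, all endomorphisms of $J_x$ are defined over $k$, cf.\
\cite{Silverberg}.

The algebra $\End(J_0)\otimes\IQ$ is semisimple. So over some finite
extension $k'$ of $k$, the space $V$ has a basis in which $\End(J_0)$ acts
by matrices over a number field. We use this basis to give coordinates on
the Grassmannian of $g$-planes in $V$. The period map sends $x\in U$ to the
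Hodge filtration of $J_x$. It is an immersion, as the Kodaira--Spencer map
is injective. After shrinking $U$ it is an injective map
\begin{equation*}
\Phi:U\rightarrow(k')^{g^2}
\end{equation*}
into a standard affine chart, given by convergent power series. We fix a
finite cover of $\cM(\cO_k)$ by such balls.

\begin{lemma}
\label{lem:height}
There is $C\ge1$, depending on the cover, such that the coordinates of
$\Phi(x)$ are algebraic of degree at most $C$ and height at most
$C\Delta(x)^C$ for all special $x\in U$.
\end{lemma}
\begin{proof}
The center $R$ of $\End(J_x)$ is an order in a product of CM fields. Its
covolume in $R\otimes\IR$ is $\ll\Delta(x)^{1/2}$ and its non-zero elements
have length $\gg1$. By Minkowski's Second Theorem, $R\otimes\IQ$ is spanned
by elements of $R$ of length $\ll\Delta(x)^{1/2}$. A suitable combination
$\beta$ of these, with bounded integer coefficients, generates the algebra
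$R\otimes\IQ$.

The Rosati involution $\dagger$ is complex conjugation on $R$, so
$\mathrm{Tr}(\beta\beta^\dagger)\ll\Delta(x)$. This trace does not change
under reduction, and it is a positive definite quadratic form on the fixed
lattice $\End(J_0)$. Thus $\beta$ acts on $V$ by a matrix over a fixed
number field whose entries have height polynomially bounded in $\Delta(x)$.

The Mumford--Tate group of $J_x$ is commutative and so lies in the center
of the endomorphism algebra. Hence the projector onto the Hodge filtration
is a polynomial in $\beta$. So this filtration is the kernel of
$\prod_\alpha(\beta-\alpha)$, where $\alpha$ runs over some of the
eigenvalues of $\beta$. We conclude by Cramer's rule.
\end{proof}

\begin{lemma}
\label{lem:axl}
Let $t\mapsto x(t)$ be a non-constant map $\IZ_p\rightarrow U$ given by
convergent power series. If $\Phi(x(\IZ_p))$ lies on an algebraic curve,
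then the Zariski closure of $\pi(x(\IZ_p))$ in $\Ag$ is weakly special of
positive dimension.
\end{lemma}
\begin{proof}
We regard $x(0)$ as a complex point. The Taylor series at $x(0)$ of $\Phi$
and of the complex period map are both obtained by solving the
Gauss--Manin connection formally. So they agree up to a linear automorphism
of the Grassmannian. The complex period map is a local inverse of the
uniformization $\mathbf u$ of the component of $\cM(\IC)$ through $x(0)$ by
the Siegel space.

It follows that the formal arc $x(t)$ is the image under $\mathbf u$ of a
non-constant formal arc on an algebraic curve in the compact dual of the
Siegel space. The latter arc is $\nu(z(t))$, where $\nu$ is a holomorphic
parametrization of a branch of the curve and $z(t)\neq0$ is a formal power
series without constant term. A regular function near $x(0)$ vanishes on
the image of $x$ if and only if it vanishes on the formal arc $x(t)$. This
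happens if and only if it vanishes on $\mathbf u\circ\nu$. So $x(\IZ_p)$
and the image of $\mathbf u\circ\nu$ have the same Zariski closure. It is
weakly special by the Ax--Lindemann Theorem of Pila and Tsimerman
\cite{PTAL}.
\end{proof}

\begin{proposition}
\label{prop:counting}
Let $K\subset\IC$ be finitely generated and let $k\supset K$ be a finite
extension of $\IQ_p$. Suppose that $A$, its endomorphisms, and a locally
closed subset $X^0\subset\Ag\times A$ are defined over $K$. Then the
following holds for all but finitely many special points $s\in\Ag$.

Let $(s,P)\in X^0$ be algebraic over $K$ and suppose that all its
conjugates over $K$ are $k$-rational. Let $H$ be an algebraic subgroup
containing $P$. Then there are a special subvariety $T\subset\Ag$ with
$\dim T\ge1$ and an algebraic subgroup $H'$ with $\dim H'=\dim H$ such that
$X^0\cap(T\times H')$ has Zariski dense projection to $T$.
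\end{proposition}
\begin{proof}
After enlarging $k$, we may assume that all points of $\cM$ above the
conjugates of $s$ are $k$-rational. This enlargement does not depend on
$s$.

The compact group $A(k)$ is a finite union of balls on each of which the
logarithm $\log:A(k)\rightarrow\Lie A_k$ is given by convergent power
series. Its kernel is the finite torsion subgroup. For a ball $U$ in our
cover and a $k$-subspace $\fh\subset\Lie A_k$ we set
\begin{equation*}
Z_\fh=\{\Phi(x);\ x\in U\text{ and $(\pi(x),Q)\in X^0$ for some $Q\in
A(k)$ with $\log Q\in\fh$}\}.
\end{equation*}
We identify $k'$ with a power of $\IQ_p$ using a basis of algebraic
numbers. Then the $Z_\fh$ are the fibers of a subanalytic family. Lemma
\ref{lem:height} remains true in the new coordinates with a larger $C$.
Indeed, these coordinates are fixed algebraic linear combinations of
conjugates of the old ones.

The identity component $H^0$ is the image of an endomorphism and so is
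defined over $K$. We take $\fh=\Lie H^0_k$. Let $H'$ be the preimage in $A$
of the finite group $(A/H^0)(k)_{\rm tors}$. As the logarithm is
functorial, a point $Q\in A(k)$ satisfies $\log Q\in\fh$ if and only if
$Q\in H'$. All conjugates of $P$ lie in $H'$.

We lift each conjugate of $s$ over $K$ to $\cM(\cO_k)$ and write $\Delta$
for the common discriminant. The intersection $K\cap\IQbar$ is a number
field. So by (\ref{eq:tsimerman}) one ball $U$ contains $\gg\Delta^b$ of
the lifts. Their images under $\Phi$ are distinct points of $Z_\fh$ of
degree at most $C$ and height at most $C\Delta^C$.

Lemma \ref{lem:height} and Northcott's Theorem show that $\cM(\cO_k)$ has
only finitely many special points of bounded discriminant. So we may assume
that $\Delta$ is large. By Theorem \ref{thm:ccl} with $\epsilon=b/(2C)$,
there is an algebraic arc in $Z_\fh$ through the image of one of the lifts.

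Since $\Phi$ is an injective immersion of a compact ball, this arc is of
the form $t\mapsto\Phi(x(t))$, as in Lemma \ref{lem:axl}, after rescaling
$t$. So the Zariski closure $T$ of $\pi(x(\IZ_p))$ is weakly special with
$\dim T\ge1$. It is special because it contains $\pi(x(0))$. By the
definition of $Z_\fh$, every $\pi(x(t))$ lies in the projection of
$X^0\cap(T\times H')$.
\end{proof}

\section{Galois Orbits of a Minimal Counterexample}
\label{sec:galois}

In this section we assume that $(*_{n-1})$ holds and that $(*_n)$ fails for
some $n\ge1$. So there is a special $s\in\Ag(\sL)$ with $\td(s)=n$ for
which $\delta(\cdot/s)$ takes a negative value. By Lemma \ref{lem:lower}
this function attains a minimum on the $\sL$-points of all abelian
varieties over $L$. Among the points where the minimum is attained, we
choose $P\in A(\sL)$ with $\lambda(P)$ as small as possible. We arrange
that $\lambda(P)=\dim A$.

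Let $S$ be the locus of $s$ and let $X\subset S\times A$ be the locus of
$(s,P)$. They satisfy the hypotheses of section \ref{sec:geometric}. Let
$H_i$ be the smallest algebraic subgroup containing $P_i$. For almost all
$i$ we have
\begin{equation*}
\dim X+\dim H_i-\dim S-\dim A=\delta(P/s)<0.
\end{equation*}
So (\ref{eq:exceptional}) holds whenever $\dim H=\rho(P)$ and $\dim
Y\ge\dim T$. By Proposition \ref{prop:geometric} with $e=1$, there is a
dense open $X^0\subset X$ with the following property.
\begin{equation}
\label{eq:open}
\parbox{0.85\textwidth}{If $T\subset\Ag$ is special with $\dim T\ge1$ and
if $H$ is an algebraic subgroup of dimension $\rho(P)$, then the projection
of $X^0\cap(T\times H)$ is not Zariski dense in $T$.}
\end{equation}

We fix a finitely generated field $K$, with algebraic closure $L$, over
which $X$, $X^0$, $A$, and all endomorphisms of $A$ are defined. A sequence
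$\sigma=(\sigma_i)$ in $\Gal(L/K)$ defines an automorphism of $\sL$ that
maps $L$ onto itself. Let $F$ be the algebraic closure of $L(s)$ in $\sL$.
If $\sigma(s)\in\Ag(F)$, then $\sigma(F)=F$, as both fields are
algebraically closed of transcendence degree $n$ over $L$. So the sequences
$\sigma$ with $\sigma(s)\in\Ag(F)$ form a group, which we denote by $\cG$.

\begin{lemma}
\label{lem:stable}
For each $\sigma\in\cG$ there are $N\ge1$ and $\psi\in\End(A)$ with
$N\sigma(P)=\psi(P)$.
\end{lemma}
\begin{proof}
Put $Q=\sigma(P)$. As $\sigma$ preserves $L$ and $F$, we have
$\lambda(Q)=\dim A$ and $\delta(Q/s)=\delta(P/s)$. Let $D\subset A^2$ be
the smallest algebraic subgroup over $L$ that contains $(P,Q)$. It projects
onto both factors. So the homomorphisms $\alpha,\beta:A\rightarrow A^2/D$
induced by $a\mapsto(a,0)$ and $a\mapsto(0,-a)$ are surjective. The point
$R=\alpha(P)=\beta(Q)$ therefore satisfies
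\begin{equation*}
\lambda(P,Q)+\lambda(R)=\lambda(P)+\lambda(Q).
\end{equation*}
It is rational over both $F(P)$ and $F(Q)$, so
\begin{equation*}
\td((P,Q)/s)+\td(R/s)\le\td(P/s)+\td(Q/s).
\end{equation*}
The smallest algebraic subgroups containing $P_i$ and $Q_i$ both map onto
the smallest one containing $R_i$. Their fiber product contains
$(P_i,Q_i)$, and hence
\begin{equation*}
\rho(P,Q)+\rho(R)\le\rho(P)+\rho(Q).
\end{equation*}
Together these give $\delta((P,Q)/s)+\delta(R/s)\le2\delta(P/s)$. By
minimality $\delta(R/s)=\delta(P/s)$, and then $\lambda(R)\ge\dim A$ by the
choice of $P$. Thus $\dim D\le\dim A$. So the first projection
$D\rightarrow A$ is surjective with finite kernel, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:degrees}
There is $d\ge1$ such that $K(s_i,P_i)$ has degree at most $d$ over both
$K(s_i)$ and $K(P_i)$ for almost all $i$.
\end{lemma}
\begin{proof}
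Consider the ultraproduct of the sets of conjugates of $P_i$ over $K(s_i)$.
Its elements are of the form $\sigma(P)$ with $\sigma\in\cG$. It is
countable by Lemma \ref{lem:stable}, and this gives the first bound.

Suppose that the second bound fails. Then the ultraproduct $\Sigma$ of the
sets of conjugates of $s_i$ over $K(P_i)$ is uncountable. Each
$s'\in\Sigma$ is special and satisfies $(s',P)\in X^0$. We choose
$s^{(1)},s^{(2)},\ldots$ in $\Sigma$ such that $s^{(j)}$ is not defined
over $F_{j-1}$, where $F_j$ is the algebraic closure of
$L(s^{(1)},\ldots,s^{(j)})$. This is possible since these fields are
countable.

The transcendence degree of $F_j(P)$ over $F_j$ does not increase with $j$.
We fix $j\ge2$ for which it is the same as for $j-1$. Then $P$ and
$s^{(j)}$ are algebraically independent over $F_{j-1}$. Let $T$ be the
smallest subvariety of $\Ag$ over $F_{j-1}$ that contains $s^{(j)}$. Then
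$\dim T\ge1$. By independence, $T$ is also the smallest subvariety over
$F_{j-1}(P)$ that contains $s^{(j)}$. Therefore $T\times\{P\}\subset X$.

The locus of $(s^{(1)},\ldots,s^{(j)})$ is a special subvariety of $\Ag^j$,
and $T$ is an irreducible component of its fiber above
$(s^{(1)},\ldots,s^{(j-1)})$. By \L o\'s's Theorem we obtain, for almost
all $i$, a component $T_i$ of the fiber above a special point such that
$\dim T_i\ge1$ and such that $T_i\times\{P_i\}$ lies in $X$ and meets
$X^0$. Such a component is special. This contradicts (\ref{eq:open}) with
$H=H_i$.
\end{proof}

We choose number fields $E_i\supset K\cap\IQbar$ of bounded degree that are
admissible for $s_i$. Let $\cG_E\subset\cG$ be the subgroup of all $\sigma$
such that each $\sigma_i$ fixes $E_i$ pointwise.

\begin{lemma}
\label{lem:finite}
The orbit of $s$ under $\cG_E$ is finite.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:degrees} it is enough to show that the orbit of $P$ is
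finite.

No non-zero endomorphism of $A$ kills $P$. So for $\sigma\in\cG_E$ the
element $\phi_\sigma=\psi/N$ of $\End(A)\otimes\IQ$ given by Lemma
\ref{lem:stable} is well-defined. Since $\sigma$ commutes with all
endomorphisms, we have $\phi_{\sigma\tau}=\phi_\tau\phi_\sigma$. Thus the
$\phi_\sigma$ form a group, which acts faithfully on $H_1(A(\IC),\IQ)$.

We claim that each $\phi_\sigma$ has finite order. Choose $m\ge1$ such that
$\alpha^m=1$ for all eigenvalues $\alpha$ of $\phi_\sigma$ that are roots
of unity. Choose a positive multiple $l_i$ of $m$ such that
$\sigma_i^{l_i}$ fixes $P_i$. Iterating the relation
$N\sigma_i(P_i)=\psi(P_i)$ gives $(\psi^{l_i}-N^{l_i})(P_i)=0$ for almost
all $i$. Now
\begin{equation*}
\psi^{l_i}-N^{l_i}=u_i(\psi^m-N^m),
\end{equation*}
where the endomorphism $u_i$ has the eigenvalues
$N^{l_i-m}(1+\alpha^m+\cdots+\alpha^{l_i-m})$. They are non-zero by the
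choice of $m$, so $u_i$ is an isogeny. Hence $(\psi^m-N^m)(P_i)$ is a
torsion point. Its degree over $K(s_i)$ is at most $d$, so its order is
bounded by Lemma \ref{lem:torsion}. Therefore a non-zero multiple of
$\psi^m-N^m$ kills $P$, and $\phi_\sigma^m=1$.

A torsion subgroup of $\mathrm{GL}_{2\dim A}(\IQ)$ has bounded exponent and
so is finite by Burnside's Theorem. It remains to treat the subgroup of
finite index on which $\phi_\sigma=1$. For such $\sigma$ and almost all
$i$, the difference $\sigma_i(P_i)-P_i$ is a torsion point. Its degree over
$KE_i(s_i)$ is at most $d^2$, because this field is Galois over $KE_i$. By
Lemma \ref{lem:torsion} the difference lies in a finite set that does not
depend on $\sigma$.
\end{proof}

\begin{proposition}
\label{prop:local}
There is a finite extension $k$ of $\IQ_p$ containing $K$ such that, for
almost all $i$, all conjugates of $(s_i,P_i)$ over $K$ are $k$-rational.
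\end{proposition}
\begin{proof}
Say the orbit in Lemma \ref{lem:finite} has $n'$ elements. Let $m$ be given
by Lemma \ref{lem:hecke} for $n'$ and for a bound on the degrees of the
$E_i$.

The fields $KE_i$ and $\IQbar$ are linearly disjoint over $E_i$. So $s_i$
has the same conjugates over $E_i$ as over $KE_i$. A sequence of such
conjugates in $\cT_m(s_i)$ defines a point of $\Ag(F)$, since $\cT_m$ is a
finite correspondence over $L$. This point lies in the $\cG_E$-orbit of
$s$. Hence $\cT_m(s_i)$ contains at most $n'$ conjugates of $s_i$ over
$E_i$ for almost all $i$.

By Lemma \ref{lem:hecke}, all completions of $E_i(s_i)$ above $p$ have
bounded degree over $\IQ_p$. So each conjugate of $s_i$ generates an
extension of $\IQ_p$ of bounded degree. The field $K$ lies in a finite
extension of $\IQ_p$. Lemma \ref{lem:degrees} thus gives the same
conclusion for each conjugate of $(s_i,P_i)$ over $K$. We take for $k$ the
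compositum of $K$ with all extensions of $\IQ_p$ up to this degree.
\end{proof}

\section{Proof of the Theorems}
\label{sec:proof}

We first show that $(*_n)$ holds for all $n$. The case $n=0$ is Lemma
\ref{lem:lower}. If there is a least $n\ge1$ for which $(*_n)$ fails, then
we are in the situation of section \ref{sec:galois}. As $\td(s)\ge1$,
almost all $s_i$ avoid any given finite set. Almost all $(s_i,P_i)$ lie in
$X^0$, and their conjugates are rational over the field $k$ of Proposition
\ref{prop:local}. So we can apply Proposition \ref{prop:counting} to one of
these points and to $H_i$. Its conclusion contradicts (\ref{eq:open}).

Now let $X$ be as in Theorem \ref{thm:main}. If $X$ does not dominate $S$,
then the Zariski closure of its projection is not special. By the
Andr\'e--Oort Theorem, the points of $X$ above special points are not
Zariski dense, and we are done. Otherwise we choose $L$ such that $A$ and
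$X$ are defined over it. The hypotheses of section \ref{sec:geometric} are
then satisfied. Each atypical component in the theorem is defined over $L$
and is $0$-exceptional. So Theorem \ref{thm:main} follows from Proposition
\ref{prop:geometric} with $e=0$.

We prove Theorem \ref{thm:curve}, for $\dim S\le1$, by induction on the
dimension of the subvariety $X$. After translating by a torsion point and
shrinking $S$ and $A$, we may assume that $X$ lies in no proper special
subvariety. An optimal subvariety of $X$ is optimal in every intermediate
irreducible subvariety. So it suffices to show that the optimal
$Y\subsetneq X$ are not Zariski dense in $X$.

Such a $Y$ has smaller defect than $X$. It thus lies in an atypical
component of $X\cap Z$, where $Z$ is the smallest special subvariety
containing $Y$. Theorem \ref{thm:main} deals with all $Z$ that project to a
point. In the remaining case $Z=S\times C$, where $C$ is a component of an
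algebraic subgroup, and
\begin{equation*}
\dim Y>\dim X+\dim C-\dim A.
\end{equation*}
Let $X'$ and $Y'$ be the Zariski closures of the projections of $X$ and $Y$
to $A$. We may assume that $Y$ meets the dense open subset on which the
fibers of $X\rightarrow X'$ have dimension $\dim X-\dim X'$. Then
\begin{equation*}
\dim Y'\ge\dim Y-\dim X+\dim X'>\dim X'+\dim C-\dim A.
\end{equation*}
By Theorem \ref{thm:abelian}, all these $Y'$ lie in one proper subvariety
of $X'$. So the corresponding $Y$ are not Zariski dense in $X$. \qed

\end{document}
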